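# The Camassa–Holm Hierarchy with Momentum of Mixed Sign: A Loop Group Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of loops is attached to initial data for the Camassa–Holm (CH) equation, with no assumption of sign or decay, and is shown to admit a Birkhoff factorization at all times. The factors give a global conservative solution of the nonlocal equations of the CH hierarchy, simultaneously. The construction is used to decide, for every one of these flows and all smooth data of finite energy, whether the wave breaks. In particular, an even flow has a global classical solution only if the momentum has constant sign.

## 1 Introduction

The Camassa–Holm (CH) equation
$$u_t+2v_xu+vu_x=0,\qquad u=2v-\tfrac12v_{xx},\tag{1}$$
models shallow water waves [CH] and is the first of a hierarchy of commuting nonlocal flows [FF, GH]. Here $v$ is the velocity and $u$ the momentum. Schiff [S], whose normalization I keep (his $f$ is $-v$), found an analog of the Segal–Wilson map [SW] for this hierarchy. It sends elements of a loop group to solutions, possibly singular, of equations related to CH by a change of coordinates involving $\sqrt u$. It therefore reaches only solutions with $u$ of constant sign. Schiff left the mixed sign case open and conjectured that it is less integrable, in a sense still to be found.

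Much has since been learnt about the first flow. For summable $u$, McKean [M1, M3] showed that a smooth wave breaks exactly when some positive momentum lies to the left of some negative momentum. Luo, Ye and Yin [LYY] recently proved this for all $v\in H^s$, $s>5/2$. Conservative solutions continue past breaking for data of finite energy [BC, HR], for data with limits at infinity [GHR], and for data that decay fast at one end and are bounded at the other [EK].

There are also explicit integrations. For summable $u$, McKean [M2] expressed the characteristics of CH, and of the commuting flows attached to its eigenvalues, by Fredholm determinants (see also [Lo]). Li [Li] treated positive Schwartz $u$ by factorizing Hilbert–Schmidt operators. For the higher equations there are algebro-geometric solutions [GH] and peakon flows [GS]. But I know of no existence theorem for them with general rough or nondecaying data, and of no criterion for breaking.

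This paper supplies both. I give a loop group map that allows any sign of $u$ and any uniformly local $H^1$ velocity, and whose factorization never fails. With it I determine exactly which smooth data of finite energy break under an arbitrary linear combination of the flows. McKean's rule turns out to govern the odd flows, even without decay. It fails for the even flows, under which every change of sign leads to breaking. A general combination is governed by a condition on the eigenvalues.

Section 2 defines the hierarchy and states these results, and can be read without loop groups. Section 3 contains the construction, and Section 4 derives the breaking criteria from it.

Some ideas are borrowed. Building Segal–Wilson flows from Weyl functions follows Kotani [K] and Remling [R]. Proposition 6 is a vanishing lemma in the manner of Zhou [Z]. Kernels of the type used below appear in [Li], and Proposition 12 is a form of the sorting property of Toda flows [DNT]. Three things are not treated: the negative flows of [S], which involve $u^{-1/2}$; uniqueness of weak solutions; and breaking of nondecaying data under flows other than those of Proposition 4.

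## 2 The CH Hierarchy and its Breaking Waves

For bounded continuous $u$, set $v_0=1$ and
$$v_n(x)=2^{-n}\int_{\mathbb R^n}e^{-|x-y_1|-|y_1-y_2|-\dots-|y_n-x|}\,u(y_1)\cdots u(y_n)\,dy .\tag{2}$$
Then $v_1=v$. For large $\lambda$, the series $g=\sum v_n\lambda^{-n}$ is twice the diagonal of the Green's function of
$$\psi_{xx}=(1-u/\lambda)\psi .\tag{3}$$
As a product of two solutions of (3), $g$ satisfies $(4\partial-\partial^3)g=2\lambda^{-1}(2u\partial+u_x)g$. So the two equations below are equivalent.

*Definition.* The $n$-th CH equation ($n\ge1$) is
$$u_{t_n}+2u\,\partial_xv_n+u_xv_n=0,\qquad\text{or}\qquad \partial_{t_n}v+\partial_xv_{n+1}=0.\tag{4}$$

The second form makes sense for rough $v$. Let $H^1_{\rm ul}$ be the space of real $v$ with $\sup_x\|v\|_{H^1(x,x+1)}<\infty$. For such $v$ put $w=v+\frac12v_x$, so that $u=2w-w_x$. On $L^2(\mathbb R)$ define
$$\Lambda\phi(x)=\int_{-\infty}^xe^{y-x}\phi(y)\,dy,\qquad K=w\Lambda+(w\Lambda)^*.\tag{5}$$
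Since $\Lambda$ maps $L^2$ to $H^1$, $K$ is bounded and self-adjoint. Now set
$$v_n(\xi)=2e^{-2\xi}\langle K^n\epsilon_1,\epsilon_1\rangle,\qquad \epsilon_1=e^x1_{x<\xi}.\tag{6}$$
If $u$ is bounded then $K=\Lambda^*u\Lambda$, and (6) reduces to (2). The nonzero eigenvalues of $K$ are then the $\lambda$ for which (3) has a solution in $H^1$. From now on $K$ is the operator of the initial data $v^0,u^0$, and $\rho=\|K\|$.

*Proposition 1.* Let $v^0\in H^1_{\rm ul}$ and $m\ge1$. There is a continuous $v(x,t)$ on $\mathbb R\times\mathbb R^m$, equal to $v^0$ at $t=0$, that solves the first $m$ CH equations in the sense of distributions. For all $x,t$,
$$|v|\le\rho,\qquad \int_x^{x+1}w^2\le2e^2\rho^2.\tag{7}$$
The solution is conservative: for large $\lambda$,
$$\partial_{t_n}\frac1g+\partial_x\frac{V_n}g=0,\qquad V_n=\sum_{k=0}^nv_k\lambda^{n-k}.\tag{8}$$
It has characteristics $X(\xi,t)$ with $X(\xi,0)=\xi$ and $X_\xi=q^2$, where $q$ is real analytic in $t$ and $q(\xi,0)=1$.

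*Note.* The $\lambda^{-1}$ term of (8) is (4). The $\lambda^{-2}$ term expresses local conservation of energy, because $2(4-\partial^2)(v_2-v^2)=v_x^2+4v^2+(v^2)_{xx}$.

Now fix a nonzero real polynomial $h(\lambda)=\sum_{n=1}^mh_n\lambda^n$ and restrict to the line $t_n=h_n\tau$. The flow is
$$u_\tau+2u\,\partial_xv_h+u_xv_h=0,\qquad v_h=\sum h_nv_n.\tag{9}$$
A *classical solution* is a $C^1$ solution $u$ that is bounded on compact time intervals. In the next three propositions $u^0$ is bounded and $C^1$.

*Proposition 2.* Let $T_*$ be the first positive time at which $\inf_\xi q=0$, or $\infty$ if there is none. Equation (9) has a unique maximal classical solution. It lives on $[0,T_*)$ and is given by
$$u(X(\xi,\tau),\tau)=u^0(\xi)/q(\xi,\tau)^4.\tag{10}$$
If $T_*<\infty$ the wave breaks: $v$ stays bounded and $v_x$ does not.

*Proposition 3.* Suppose $v^0\in H^1(\mathbb R)$. The classical solution of (9) exists for all $\tau\ge0$ if one of the following holds:

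- (a) $u^0\ge0$ everywhere, or $u^0\le0$ everywhere;
- (b) $u^0\le0$ to the left of some point, $u^0\ge0$ to its right, and $\lambda h(\lambda)\ge0$ at every eigenvalue of $K$;
- (c) $u^0\ge0$ to the left of some point, $u^0\le0$ to its right, and $\lambda h(\lambda)\le0$ at every eigenvalue of $K$.

In every other case $q$ vanishes at some $\xi$ and some $\tau>0$, so the wave breaks.

*Note.* If $u^0$ takes both signs, $K$ has infinitely many eigenvalues of each sign. So for even $n$, the $n$-th equation breaks all such data in both time directions. For $h=\lambda-\gamma\lambda^3$ with $\gamma>0$, mixed sign data arranged as in (b) stay smooth exactly when $\gamma\rho^2\le1$. And for any one $h$, the solution is classical for all real $\tau$ exactly when $u^0$ has constant sign.

*Proposition 4.* Suppose $h(\lambda)/\lambda>0$ for real $\lambda\ne0$, as for $h=\lambda^n$ with $n$ odd. No decay is assumed. If $u^0$ is positive somewhere to the left of $\xi$ and negative somewhere to its right, then $q(\xi,\cdot)$ has infinitely many positive zeros. Otherwise it has none. The classical solution is global if and only if no positive momentum lies to the left of negative momentum.

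## 3 The Loop Group Construction for CH

### 3.1 The Matrix Attached to the Initial Data

Put $\alpha=e^x$ and $\beta=e^{-x}w$, with $w$ taken from $v^0$. Then
$$K\phi(x)=\beta(x)\int_{-\infty}^x\alpha\phi+\alpha(x)\int_x^\infty\beta\phi .$$
Given $\xi$, let $P$ be multiplication by $1_{x>\xi}$ and let $\epsilon_2=P\beta$. Write
$$\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \nu=\begin{pmatrix}\alpha\\-\beta\end{pmatrix},\quad N=\nu\nu^TJ .$$
Equation (3) will be replaced by the system
$$F_x=NF/\lambda.\tag{11}$$
When $w$ is $C^1$, a direct calculation shows that $\psi=e^{-x}F_1$ solves (3) and that $\lambda(\psi_x+\psi)=\nu^TJF$. Let $\mathcal T(x,\xi)$ be the fundamental matrix of (11) with $\mathcal T(\xi,\xi)=I$. It is analytic for $\lambda\neq0$ and equals $I$ at $\lambda=\infty$. Define
$$M(\xi,\lambda)=\sigma+2\big[\langle(\lambda-K)^{-1}\epsilon_j,\epsilon_i\rangle\big]_{i,j=1,2}=\sigma+\int\frac{dR(\mu)}{\lambda-\mu}.\tag{12}$$
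Here $R$ is a real positive semidefinite matrix measure carried by the spectrum of $K$.

*Proposition 5.* For $|\lambda|>\rho$ we have $\det M=-1$ and $M_\xi=(NM+MN^T)/\lambda$. For $p\in\mathbb C^2$ and $\pm(x-\xi)>0$,
$$(\lambda-K)^{-1}(p_1\epsilon_1+p_2\epsilon_2)(x)=\frac1{2\lambda}\,\nu(x)^TJ\,\mathcal T(x,\xi)(M\pm J)p.\tag{13}$$

*Proof.* Call the left side of (13) $\phi$, and put
$$F=\Big(\int_{-\infty}^x\alpha\phi+p_21_{x>\xi},\ \int_x^\infty\beta\phi+p_11_{x<\xi}\Big)^T.$$
Then $\lambda\phi=\nu^TJF$, so $F$ solves (11) on each side of $\xi$. Also $F(\xi\pm)=\frac12(M\pm J)p$. This gives (13).

Call a solution of (11) *recessive* at $+\infty$ if $\phi=\nu^TJF/\lambda$ is square integrable there and $F_2\to0$. Such a solution satisfies $(\lambda-PKP)P\phi=F_1(\xi)\epsilon_2$, so it is determined by $F_1(\xi)$. These solutions thus form a space of dimension at most one. The same holds at $-\infty$, with the roles of $F_1$ and $F_2$ exchanged.

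The columns of $M+J$ are values of solutions recessive at $+\infty$, and those of $M-J=(M+J)^T$ are values of solutions recessive at $-\infty$. Hence $M+J=\gamma(\xi)F_+F_-^T$ for two fixed solutions $F_\pm$. The antisymmetric part gives $\gamma\det(F_+,F_-)=2$. Since $\operatorname{tr}N=0$, the determinant is constant, and so is $\gamma$. Both claims follow, because $\det(M+J)=\det M+1$ and $NJ+JN^T=0$. ∎

### 3.2 The Loop Group $G$

Let $G$ be the group of maps from the circle $|\lambda|=\rho+1$ to $SL(2,\mathbb C)$ with absolutely convergent Fourier series. Let $G_+$ consist of the maps that extend analytically inside the circle. Let $G_-$ consist of those that extend analytically outside it with value $I$ at $\infty$.

I use Birkhoff's theorem [PS, ch. 8; CG]. Every $U\in G$ has the form $S^{-1}\operatorname{diag}(\lambda^k,\lambda^{-k})Y$, where $k\ge0$, $Y\in G_+$, and $S$ is a constant matrix times an element of $G_-$. The loops with $k=0$ form the open set $G_-G_+$, called the *big cell*. There $U=S^{-1}Y$ with unique $S\in G_-$ and $Y\in G_+$, and the factors depend analytically on $U$.

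Put $\Pi=-MJ$. It is traceless, $\Pi^2=I$, and $\Pi_\xi=[N,\Pi]/\lambda$. The loops attached to the data are
$$U(\xi,t)=e^{\theta\Pi}=\cosh\theta\,I+\sinh\theta\,\Pi,\qquad \theta(\lambda)=\sum_{n=1}^mt_n\lambda^n.\tag{14}$$
Since $\det U=1$ and $M\mp J=(\Pi\mp I)J$,
$$UMU^T=M,\qquad U(M\mp J)=e^{\mp\theta}(M\mp J).\tag{15}$$

*Proposition 6.* $U(\xi,t)$ lies in the big cell for all real $\xi$ and $t$.

*Proof.* Suppose $k>0$, and let $\eta$ be the first row of $S/\lambda$. Then $\eta\ne0$, $\eta$ is analytic outside the circle, and $\eta(\infty)=0$. The row $\zeta=\eta U$ extends analytically inside the circle, so it is entire.

Write $\zeta^\#(\lambda)=\overline{\zeta(\bar\lambda)}$. Since $U^\#=U$, (15) gives
$$\zeta M\zeta^{\#T}=\eta M\eta^{\#T}=O(\lambda^{-2}).$$
Integrating round the circle and using (12), we get $\int\zeta\,dR\,\bar\zeta^T=0$. By positivity, $\zeta(\mu)\,dR(\mu)=0$. Therefore
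$$\zeta M=\zeta\sigma+\int\frac{\zeta(\lambda)-\zeta(\mu)}{\lambda-\mu}\,dR(\mu)$$
is entire. By (15), $\eta(M\mp J)=e^{\pm\theta}\zeta(M\mp J)$. These two functions are entire and vanish at $\infty$, so both are zero. Subtracting gives $\eta J=0$, a contradiction. ∎

### 3.3 The Map from Loops to Solutions of the CH Hierarchy

Write $U=S^{-1}Y$. The factor $Y=SU$ is entire, and by uniqueness it is real for real $\lambda$. Both factors are real analytic in $t$ and locally absolutely continuous in $\xi$. Define
$$\tilde M=YMY^T=SMS^T=\begin{pmatrix}a&c\\c&b\end{pmatrix},\qquad \tilde\nu=Y|_{\lambda=0}\,\nu=\begin{pmatrix}\tilde\alpha\\-\tilde\beta\end{pmatrix},$$
together with $\tilde\Pi=-\tilde MJ=S\Pi S^{-1}$ and $\tilde N=\tilde\nu\tilde\nu^TJ$.

*Proposition 7.* Let $Z_n$ be the polynomial part of $\lambda^n\tilde\Pi$. Then
$$\tilde M=\sigma+\int\frac{Y(\mu)\,dR(\mu)\,Y(\mu)^T}{\lambda-\mu},\tag{16}$$
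$$Y_\xi=(\tilde NY-YN)/\lambda,\qquad Y_{t_n}=Z_nY.\tag{17}$$
Consequently
$$\tilde M_\xi=(\tilde N\tilde M+\tilde M\tilde N^T)/\lambda,\qquad \tilde M_{t_n}=Z_n\tilde M+\tilde MZ_n^T,\qquad \tilde\nu_{t_n}=Z_n(0)\tilde\nu.\tag{18}$$

*Proof.* The difference between $YMY^T$ and the integral in (16) is entire. It tends to $\sigma$ at $\infty$, because $YMY^T=SMS^T$. This proves (16).

From $U_\xi=[N,U]/\lambda$ we get
$$Y_\xi Y^{-1}+YNY^{-1}/\lambda=S_\xi S^{-1}+SNS^{-1}/\lambda .$$
The left side is analytic except for a simple pole at $0$ with residue $\tilde N$. The right side vanishes at $\infty$. So both equal $\tilde N/\lambda$. Similarly $Y_{t_n}Y^{-1}=S_{t_n}S^{-1}+\lambda^n\tilde\Pi$, where the left side is entire and $S_{t_n}S^{-1}=O(1/\lambda)$. ∎

The next result expresses the first row $y$ of $Y$ through $K$. Put $E=e^{2\theta(K)}$.

*Proposition 8.* The function $\phi=e^{-\theta(K)}\big(y_1(K)\epsilon_1+y_2(K)\epsilon_2\big)$ satisfies
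$$\phi=e^x\ \text{ for }x<\xi,\qquad E\phi=0\ \text{ for }x>\xi.\tag{19}$$
If $\zeta\in L^2$ equals $\gamma e^x$ for $x<\xi$ and $PE\zeta=0$, then $\zeta=\gamma\phi$. Moreover
$$a(\lambda)=2\langle(\lambda-K)^{-1}\phi,E\phi\rangle .\tag{20}$$
If $w$ is continuous, then $\phi(\xi-)-\phi(\xi+)=\tilde\alpha$.

*Proof.* The functions $E\phi$ and $\phi$ are
$$\frac1{2\pi i}\oint e^{\pm\theta}(\lambda-K)^{-1}(y_1\epsilon_1+y_2\epsilon_2)\,d\lambda ,$$
with the upper and lower sign respectively. For $\pm(x-\xi)>0$ insert (13). By (15), $e^{\pm\theta}(M\pm J)y^T=(M\pm J)S^T(1,0)^T$. This is analytic outside the circle. At $\infty$ it equals $0$ for the upper sign and $(0,2)^T$ for the lower. Taking the residue at $\infty$ gives (19).

The statement about $\zeta$ holds because $PEP$ is positive definite on $PL^2$. Formula (20) is the first entry of (16). Finally, if $w$ is continuous, so is every function in the range of $K$. The jump of $\phi$ is then that of $y_1(0)\epsilon_1+y_2(0)\epsilon_2$, which is $\tilde\alpha$. ∎

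*Proof of Proposition 1.* Let $a_n,b_n,c_n$ be the coefficients of $\lambda^{-n-1}$ in $a,b,c$. By (20), $a_0>0$. By (16) they are moments of a positive matrix measure on $[-\rho,\rho]$, so
$$|a_n|\le\rho^na_0,\qquad |b_n|\le\rho^nb_0,\qquad |c_n|\le\rho^n\sqrt{a_0b_0}.\tag{21}$$
The identity $c^2=1+ab$ gives $c_0=0$ and $2c_1=a_0b_0$. Hence
$$a_0b_0\le4\rho^2.\tag{22}$$
Let $A_n,C_n$ be the polynomial parts of $\lambda^na,\lambda^nc$. Then (18) contains
$$\lambda a_\xi=2\tilde\alpha\tilde\beta a+2\tilde\alpha^2c,\qquad \lambda b_\xi=-2\tilde\alpha\tilde\beta b-2\tilde\beta^2c,\tag{23}$$
$$a_{t_n}=2(C_na-A_nc),\qquad \tilde\alpha_{t_n}=C_n(0)\tilde\alpha+A_n(0)\tilde\beta.\tag{24}$$
In particular $\partial_\xi a_0=2\tilde\alpha^2$ and $\partial_{t_n}a_0=2a_n$. Define
$$X=\tfrac12\log a_0,\qquad q=\tilde\alpha e^{-X}.$$
Then $X_\xi=q^2$, $X_{t_n}=a_n/a_0$, and $|X-\xi|\le\sum|t_n|\rho^n$.

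The map $(\xi,t)\mapsto(X,t)$ is thus continuous, proper and onto. By (23), $a$ is constant on its fibers. So
$$g(X,t,\lambda)=\lambda a/a_0,\qquad v_n(X,t)=a_n/a_0$$
define continuous functions of $(x,t)$, with $|v_n|\le\rho^n$. Put $v=v_1$. At $t=0$ we have $Y=I$, so $v=v^0$.

Next I prove (8). Multiplying the first equation of (23) by $\lambda^n$ and keeping positive powers gives
$$\lambda\,\partial_\xi A_n=2\tilde\alpha\tilde\beta\,(A_n-A_n(0))+2\tilde\alpha^2(C_n-C_n(0)).$$
With (23) and (24), this yields
$$\partial_{t_n}\frac{\tilde\alpha^2}{\lambda a}+\partial_\xi\frac{A_n}a=0,\qquad\text{that is,}\qquad \partial_{t_n}\frac{X_\xi}g+\partial_\xi\frac{V_n-v_n}g=0.$$
Here $g\neq0$ for $|\lambda|>3\rho$. Multiply by a test function evaluated at $(X,t)$, integrate by parts, and substitute $x=X(\xi,t)$. The result is (8), whose $\lambda^{-1}$ term is (4).

It remains to show that, for almost every $t$, these $v_n$ are the ones that (6) assigns to $v(\cdot,t)$. Since $q$ is analytic in $t$ and $q(\xi,0)=1$, Fubini's theorem shows that for almost every $t$ we have $q\ne0$ for almost every $\xi$. Fix such a $t$. Then $X(\cdot,t)$ has a locally absolutely continuous inverse. Put $w=a_0\tilde\beta/\tilde\alpha$, as a function of $x$. We have
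$$\tilde\alpha^2d\xi=e^{2x}dx,\qquad\tilde\alpha\tilde\beta\,d\xi=w\,dx,\qquad\tilde\beta^2d\xi=e^{-2x}w^2dx.$$
So in the variable $x$, $\tilde N$ becomes the matrix $N$ of this $w$. Equation (23) gives $v_x+2v=2w$. With (22), it also gives
$$\int_x^\infty e^{-2y}w^2dy\le b_0/2\le2\rho^2e^{-2x}.$$
This proves (7) for almost every $t$, and continuity of $v$ extends it to all $t$.

Now compare $\tilde M$ with the matrix (12) built from $v(\cdot,t)$. Both satisfy (23) and $c^2=1+ab$. By (21) and (22), both have $a_n\to0$ as $x\to-\infty$ and $b_n\to0$ as $x\to+\infty$. These conditions determine $a_n,b_n,c_n$ recursively, so the two matrices agree. ∎

## 4 The Derivation of the Breaking Criteria

From here on $u^0$ is bounded and $C^1$, and $\theta=\tau h$.

### 4.1 Classical Solutions

*Proof of Proposition 2.* Put $r=\tilde\beta e^X$. By (18),
$$q_{t_n}=(c_{n-1}-v_n)q+v_{n-1}r,\qquad r_{t_n}=-a_0b_{n-1}q-(c_{n-1}-v_n)r.\tag{25}$$
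The coefficients are bounded, by (21) and (22), and so are the initial values $(1,w)$. Hence $q$ and $q_\tau$ are bounded on compact time intervals, uniformly in $\xi$. So $\inf_\xi q$ is continuous in $\tau$, and $T_*>0$.

The initial $w$ is $C^2$, so $\tilde\nu$ is $C^2$. By (17), $Y_\xi=\tilde NY_\lambda-Y_\lambda N$ at $\lambda=0$. Since $N\nu=0$, the vector $Y_\xi\nu$ at $\lambda=0$ is a multiple of $\tilde\nu$. Therefore
$$\det(\tilde\nu,\tilde\nu_\xi)=\det(\nu,\nu_\xi)=u^0.$$
Where $q\neq0$, this gives $u=-e^{2x}(e^{-2x}w)_x=u^0/q^4$, which is (10). Differentiating $u(X,\tau)X_\xi^2=u^0$ in $\tau$ gives (9). We thus have a classical solution on $[0,T_*)$.

Conversely, take any classical solution. By (2), $v_h$ and $\partial_xv_h$ are bounded on compact time intervals. So the flow $\hat X$ of $v_h$ has $\hat X_\xi$ bounded above and below there, and $u(\hat X,\tau)\hat X_\xi^2=u^0$. Substituting $y_i=\hat X(\xi_i)$ in (2) gives
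$$\hat X_\tau=\sum_nh_n2^{-n}\int e^{-|\hat X(\xi)-\hat X(\xi_1)|-\dots-|\hat X(\xi_n)-\hat X(\xi)|}\prod_i\frac{u^0(\xi_i)\,d\xi_i}{\hat X_\xi(\xi_i)} .$$
The $\xi$-derivative of each integral is the same integral with the extra factor $-\hat X_\xi(\xi)\big(\operatorname{sgn}(\xi-\xi_1)+\operatorname{sgn}(\xi-\xi_n)\big)$. On any set $\gamma^{-1}\le\hat X_\xi\le\gamma$ the kernels decay exponentially, so the right side is Lipschitz in the $W^{1,\infty}$ norm. Gronwall's inequality gives $\hat X=X$. Thus $\hat X_\xi=q^2$, and the solution cannot reach $T_*$.

Finally $w=r/q$. If $v_x$ were bounded up to a finite $T_*$, then by (25) so would be $q_\tau/q$, contrary to the definition of $T_*$. ∎

Equation (9) has two symmetries:

- $u\to-u$, $h(\lambda)\to h(-\lambda)$, which reverses the spectrum of $K$;
- $u(x)\to u(-x)$, $h\to-h$, which preserves it.

By uniqueness they act on $q^2$ in the obvious way for small $\tau$. By analyticity they do so for all $\tau$.

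The zero curvature formulation in [S] uses the frame $(\psi,\psi_x)$. Up to a constant matrix, this frame is $DF$, where
$$D=\begin{pmatrix}1/\alpha&0\\\beta/\lambda&\alpha/\lambda\end{pmatrix},\qquad D^{-1}=\begin{pmatrix}\alpha&0\\-\beta&\lambda/\alpha\end{pmatrix}.$$

*Proposition 9.* The loop $DUD^{-1}$ lies in the big cell if and only if $q\neq0$.

*Proof.* If $\tilde\alpha\ne0$, form $\tilde D$ from $\tilde\alpha,\tilde\beta$ as $D$ was formed from $\alpha,\beta$. Then $\tilde DSD^{-1}$ is analytic at $\infty$, since $S=I+O(1/\lambda)$. Also $\tilde DYD^{-1}$ is entire, since its only possible residue is $\tilde\nu^TJ\tilde\nu=0$. Both have determinant 1, so they factorize $DUD^{-1}$.

If $\tilde\alpha=0$, let $\eta$ be the first row of $SD^{-1}/\lambda$. It is nonzero and vanishes at $\infty$, while $\eta DUD^{-1}=(y\nu/\lambda,\ y_2/\alpha)$ is entire. For a loop in the big cell, Liouville's theorem forbids this. ∎

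*Note.* This gives a precise form to Schiff's conjecture. The factorization of $U$ and the conservation laws (8) are indifferent to the sign of $u$. But in the frame $(\psi,\psi_x)$, a finite energy orbit stays in the big cell for all real $\tau$ exactly when $u$ has constant sign, by Proposition 3.

### 4.2 The Zeros of $q$

Fix $\xi$. Let $\varsigma=-1$ where $u^0<0$, and $\varsigma=1$ elsewhere. Define
$$B=\Lambda^*|u^0|^{1/2}:L^2(\xi,\infty)\to L^2(\mathbb R),\qquad \Phi(\mu)=\frac{e^{2\tau h(\mu)}-1}\mu,\qquad \Gamma=\varsigma+B^*\Phi(K)B .$$

*Proposition 10.* $\Gamma$ is a self-adjoint Fredholm operator. It is invertible if and only if $q(\xi,\tau)\ne0$, and then
$$|q|\ge e^{-|X-\xi|}\big(1+\|u^0\|_\infty\|\Phi(K)\|\,\|\Gamma^{-1}\|\big)^{-1}.\tag{26}$$

*Proof.* Let $\mathcal A=1+B\varsigma B^*\Phi(K)$. Functions in the range of $B$ are continuous, and are multiples of $e^x$ for $x<\xi$. Also $PB\varsigma B^*=PK$, so $P\mathcal A=PE$. Thus $\mathcal A$ differs by rank at most one from the invertible operator $1-P+PE$, and it is Fredholm of index zero.

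By Proposition 8,
$$\mathcal A\phi=\tilde\alpha e^{-\xi}\epsilon_1,$$
and the kernel of $\mathcal A$ consists of multiples of $\phi$. So $\mathcal A$ is invertible exactly when $\tilde\alpha\neq0$.

Now $\varsigma\Gamma=1+\varsigma B^*\Phi(K)B$ is Fredholm, or invertible, exactly when $\mathcal A$ is. In the invertible case $\mathcal A^{-1}=1-B\Gamma^{-1}B^*\Phi(K)$. Since $\|\phi\|\ge\|\epsilon_1\|$ and $\|B\|^2\le\|u^0\|_\infty$, (26) follows. ∎

*Proposition 11.* On any compact interval of times $\tau\ge0$, $q$ has a positive lower bound, independent of $\xi$, in each of these cases:

- (i) $u^0$ has constant sign;
- (ii) $h(\mu)/\mu\ge0$ on the spectrum of $K$, and either $u^0\ge0$ to the right of $\xi$ or $u^0\le0$ to its left.

*Proof.* By the symmetries we may take $u^0\ge0$ everywhere in (i), and to the right of $\xi$ in (ii). Then $\varsigma=1$ on $(\xi,\infty)$.

In (ii), $\Phi(K)\ge0$, so $\Gamma\ge1$. In (i), $K=B_0B_0^*$ with $B_0=\Lambda^*(u^0)^{1/2}$ on the whole line. Then $\Gamma$ is a compression of $1+B_0^*\Phi(K)B_0=e^{2\tau h(B_0^*B_0)}$, which is bounded below. Apply (26). ∎

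*Proof of Proposition 4.* By Propositions 2 and 11, only the claim of infinitely many zeros remains. Let $u^0$ be positive somewhere to the left of $\xi$ and negative somewhere to its right. Suppose $q(\xi,\tau)\ne0$ for $\tau\ge\tau_0$.

Split $L^2(\xi,\infty)$ according to the sign of $\varsigma$. Since $\Phi\ge0$, we have $\Gamma_{++}\ge1$. The Schur complement $\Sigma=\Gamma_{--}-\Gamma_{-+}\Gamma_{++}^{-1}\Gamma_{+-}$ is Fredholm and norm continuous in $\tau$, and equals $-1$ at $\tau=0$. So its essential spectrum stays negative. The number $d$ of its nonnegative eigenvalues is therefore finite, and it is constant for $\tau\ge\tau_0$.

Fix a subspace of dimension $d+1$ in the negative part. For each $\tau\ge\tau_0$ it contains a unit vector $\omega_\tau$ with $\langle\Sigma\omega_\tau,\omega_\tau\rangle\le0$. Put $\Omega_\tau=\omega_\tau-\Gamma_{++}^{-1}\Gamma_{+-}\omega_\tau$. Then $\langle\Gamma\Omega_\tau,\Omega_\tau\rangle\le0$, that is,
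$$\|\Omega_\tau-\omega_\tau\|^2+\langle\Phi(K)B\Omega_\tau,B\Omega_\tau\rangle\le1.$$
Along a sequence $\tau\to\infty$, $\Omega_\tau$ has a weak limit $\Omega$ whose negative part is a unit vector. So $\varphi=B\Omega\neq0$. Since $\Phi\to\infty$ uniformly on compact subsets of $\mu>0$, the spectral measure of $\varphi$ is carried by $\mu\le0$.

It follows that $\psi(\cdot,z)=\Lambda(1-zK)^{-1}\varphi$ is analytic in $z$ off the negative axis. It solves
$$\psi_{xx}=(1-zu^0)\psi-|u^0|^{1/2}\Omega,$$
and the last term vanishes for $x<\xi$. For $z=k^2$ with $\operatorname{Re}k\ge1$, and $\mu\le0$, we have $|1-z\mu|\ge1/|k|$. So $\psi/k$ is bounded in this half plane.

Take an interval to the left of $\xi$ on which $u^0\ge\delta>0$. For $k=1+is$ with $|s|>1$, we have there
$$(|\psi|^2)_{xx}\ge2\delta(s^2-1)|\psi|^2.$$
By the maximum principle, $\psi$ decays exponentially in $|s|$ at each interior point. A bounded analytic function in a half plane with such boundary decay is zero, because its logarithmic integral diverges. Hence $\psi$ vanishes on the interval, and so for all $x\le\xi$.

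Thus $\psi$ solves an initial value problem with zero data at $\xi$, and is entire in $z$ for every $x$. For compactly supported $f$, the function $\langle(1-zK)^{-1}\varphi,\Lambda^*f\rangle$ is then entire. The vectors $\Lambda^*f$ are dense, so Stieltjes inversion gives $K\varphi=0$. This means $u^0\Lambda\varphi=0$, whence $\|\varphi\|^2=\langle\Omega,B^*\varphi\rangle=0$. This is a contradiction. ∎

### 4.3 General Flows

Now let $v^0\in H^1(\mathbb R)$. The kernel of $K$ is $e^{-|x-y|}w(\max(x,y))$, so $K$ is Hilbert–Schmidt. For $\lambda<0$ outside the spectrum, consider the operator
$$\Delta(\tau)=P(K-\lambda)EP\quad\text{on }L^2(\xi,\infty).$$
It is $|\lambda|$ plus a compact operator. Eigenvalues are counted with multiplicity.

*Proposition 12.* Suppose $u^0\not\equiv0$ on $(\xi,\infty)$. Let $j$ be the number of eigenvalues $\mu<\lambda$ of $K$ with $h(\mu)>0$. For large $\tau$, $\Delta(\tau)$ has at least $j$ negative eigenvalues.

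*Proof.* Assume $j>0$, and let $h_*$ be the least of these values $h(\mu)$. Let $\mathcal E$ be the span of all eigenvectors with $h(\mu)\ge h_*$. It has finite dimension, because $h(0)=0$.

I claim $P$ is injective on $\mathcal E$. Suppose $\sum\phi_i=0$ for $x>\xi$, where $K\phi_i=\mu_i\phi_i$ and the $\mu_i$ are distinct. The functions $\psi_i=\Lambda\phi_i$ solve (3) with $\lambda=\mu_i$, and $(1-\partial^2)\sum\psi_i=0$ for $x>\xi$. On an interval there where $u^0\ne0$, repeated use of (3) gives $\sum\mu_i^{-k}\psi_i=0$ for all $k\ge1$. So each $\psi_i$ vanishes on that interval, and hence everywhere.

The orthogonal projection of $L^2(\xi,\infty)$ to $\mathcal E$ is therefore onto. Choose a $j$-dimensional subspace that projects onto the span of the $j$ eigenvectors in the statement. On its unit sphere,
$$\langle\Delta\zeta,\zeta\rangle\le-\gamma e^{2\tau h_*}+O(e^{2\tau h'}),\qquad \gamma>0,\quad h'<h_* .\qquad∎$$

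Proposition 12 says that negative eigenvalues with $h>0$ must end up to the right of the characteristic $\xi$. The next proof shows that the small ones cannot cross an interval of positive momentum that never breaks.

*Proposition 13.* Suppose $h>0$ on some interval $(-\delta,0)$, and $q>0$ for all $\xi$ and all $\tau\ge0$. Then no negative momentum lies to the left of positive momentum.

*Proof.* Suppose otherwise. Choose $\xi_{-3}<\dots<\xi_3$ in an interval where $u^0>0$, with negative momentum somewhere to its left. Put $x_i=X(\xi_i,\tau)$. By (10), each of the six integrals $\int_{x_i}^{x_{i+1}}\sqrt u\,dx$ is independent of $\tau$ (this invariant is also used in [LYY]). Let $\ell>0$ be the least of them. The constants below do not depend on $\tau$.

*Step 1: the six intervals cannot become short.* Suppose one has length $L\le1$. Let $\omega$ be the distance to its endpoints, raised to the power $3/4$. By Cauchy–Schwarz, $u=2w-w_x$ and (7),
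$$\ell^2\le\int\frac1\omega\int u\,\omega=\int\frac1\omega\int w\,(2\omega+\omega_x)\le{\rm const}\cdot L^{1/2}.$$
So all six lengths are at least some $L_0>0$.

*Step 2: $g(x_0,\tau,\lambda)$ never vanishes, for suitable $\lambda$.* $K$ has $O(\varepsilon^{-2})$ eigenvalues below $-\varepsilon$. So there are $\lambda<0$, arbitrarily close to $0$, whose distance from the spectrum is at least ${\rm const}\cdot|\lambda|^3$. For these, (16) gives
$$|g(x,\tau,\lambda)|\le{\rm const}\cdot\lambda^{-2}\quad\text{for all }x,\tau.\tag{27}$$

By analytic continuation, $\det\tilde M=-1$ and the first equation of (18) hold at such $\lambda$. Write the rank one matrix $\tilde M+J$ as $2F_+F_-^T$ at one point, and continue $F_\pm$ as solutions of $F_\xi=\tilde NF/\lambda$. This shows that $g=2\psi_+\psi_-/W$, where $\psi_\pm$ are real solutions of (3) at time $\tau$ and $W$ is their Wronskian.

Suppose $g(x_0)=0$. After rescaling, $|g|=2|\psi\hat\psi|$, where the solutions $\psi,\hat\psi$ have $\psi(x_0)=0$, $\psi_x(x_0)=1$ and $\hat\psi(x_0)=1$. On $[x_{-3},x_3]$ we have $1-u/\lambda\ge1$, so positive solutions are convex. Hence $\hat\psi\ge1$ on at least one side of $x_0$. Say it is the right side; the other case is the mirror image. There $\psi\psi_x$ increases, $\psi\psi_x\ge L_0$ at $x_1$, and
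$$(\log\psi\psi_x)_x=\frac{\psi_x}\psi+\frac{\psi_{xx}}{\psi_x}\ge2\sqrt{\frac{\psi_{xx}}\psi}\ge2\sqrt{\frac u{|\lambda|}} .$$
Integrate this over $[x_1,x_2]$, and then integrate $(\psi^2)_x$ over $[x_2,x_3]$. We obtain
$$|g(x_3)|\ge2\psi(x_3)\ge2L_0\,e^{\ell/\sqrt{|\lambda|}}.$$
For small $|\lambda|$ this contradicts (27). Thus $a(\xi_0,\tau,\lambda)\neq0$ for all $\tau\ge0$.

*Step 3: counting.* Take $\xi=\xi_0$ and such a $\lambda$. Then $\Delta(\tau)$ is invertible for all $\tau\ge0$. Indeed, suppose $\Delta\zeta=0$ with $\zeta\ne0$. The function $(K-\lambda)\zeta$ is a multiple of $e^x$ for $x<\xi$ and is annihilated by $PE$. By Proposition 8 it equals $\gamma\phi$, and $\gamma\ne0$. Then (19) and (20) give $a(\lambda)=-2\gamma^{-1}\langle\zeta,E\phi\rangle=0$, contrary to Step 2. So the number of negative eigenvalues of $\Delta(\tau)$ is constant.

Let $n(\lambda)$ be the number of eigenvalues of $K$ below $\lambda$. Let $n_0$ be the number of negative eigenvalues with $h\le0$, which is finite. By Proposition 12, $\Delta(0)$ has at least $n(\lambda)-n_0$ negative eigenvalues. That is, $K-\lambda$ is negative definite on a subspace of $L^2(\xi,\infty)$ of that dimension.

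Now take an $(n_0+1)$-dimensional space of functions $f+f_x$, with $f$ smooth and compactly supported in an interval to the left of $\xi$ where $u^0<0$. On it $K=\Lambda^*u^0\Lambda$ is negative definite, and so is $K-\lambda$ once $|\lambda|$ is small. This space is orthogonal to $L^2(\xi,\infty)$ for the form of $K-\lambda$. So $K-\lambda$ is negative definite on a space of dimension $n(\lambda)+1$, which is impossible. ∎

*Proof of Proposition 3.* If $u^0\not\equiv0$, the spectrum of $K$ is the closure of its nonzero eigenvalues. So (a) and (b) give global solutions by Propositions 2 and 11. Case (c) follows from (b) by the first symmetry.

Conversely, suppose $u^0$ takes both signs and $q>0$ for all $\xi$ and $\tau\ge0$. The polynomial $h$ has a definite sign on some interval $(-\delta,0)$. By Proposition 13 and the second symmetry, either no negative momentum lies to the left of positive momentum, or none lies to its right. So $u^0$ is arranged as in (b) or as in (c). By the first symmetry we may assume it is as in (b), with dividing point $\xi$.

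At this $\xi$, $\Gamma$ equals $1$ at $\tau=0$ and is always invertible, by Proposition 10. So it is always positive. For $\zeta\in L^2(\xi,\infty)$ we have $BB^*\zeta=K\zeta$, and therefore
$$\langle KE\zeta,\zeta\rangle=\langle\Gamma B^*\zeta,B^*\zeta\rangle\ge0 .$$
Hence $\Delta(\tau)\ge0$ for all $\lambda<0$ and $\tau\ge0$. By Proposition 12, $h\le0$ at every negative eigenvalue. Applying both symmetries together shows that $h\ge0$ at every positive eigenvalue. This is (b). ∎

## References

[BC] A. Bressan, A. Constantin, Arch. Ration. Mech. Anal. 183 (2007) 215–239.

[CG] K. Clancey, I. Gohberg, *Factorization of Matrix Functions and Singular Integral Operators*, Birkhäuser, 1981.

[CH] R. Camassa, D. Holm, Phys. Rev. Lett. 71 (1993) 1661–1664.

[DNT] P. Deift, T. Nanda, C. Tomei, SIAM J. Numer. Anal. 20 (1983) 1–22.

[EK] J. Eckhardt, A. Kostenko, Proc. Lond. Math. Soc. 130 (2025) e70050; arXiv:2310.06658.

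[FF] B. Fuchssteiner, A. Fokas, Physica D 4 (1981) 47–66.

[GH] F. Gesztesy, H. Holden, Rev. Mat. Iberoam. 19 (2003) 73–142.

[GHR] K. Grunert, H. Holden, X. Raynaud, arXiv:1106.4125.

[GS] A. Górski, J. Szmigielski, arXiv:1710.01149.

[HR] H. Holden, X. Raynaud, Comm. Partial Differential Equations 32 (2007) 1511–1549.

[K] S. Kotani, arXiv:1803.03056.

[Li] L.-C. Li, arXiv:math/0601156.

[Lo] E. Loubet, in *Probability, Geometry and Integrable Systems*, MSRI Publ. 55 (2007).

[LYY] Z. Luo, W. Ye, Z. Yin, arXiv:2612.09972.

[M1] H. McKean, Asian J. Math. 2 (1998) 867–874.

[M2] H. McKean, Comm. Pure Appl. Math. 56 (2003) 638–680.

[M3] H. McKean, Comm. Pure Appl. Math. 57 (2004) 416–418.

[PS] A. Pressley, G. Segal, *Loop Groups*, Oxford, 1986.

[R] C. Remling, arXiv:1712.00503.

[S] J. Schiff, *The Camassa–Holm equation: a loop group approach*, arXiv:solv-int/9709010.

[SW] G. Segal, G. Wilson, Publ. Math. IHÉS 61 (1985) 5–65.

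[Z] X. Zhou, SIAM J. Math. Anal. 20 (1989) 966–986.
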